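# The Harder–Narasimhan law of the J-flow and the inverse σₖ-flows

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the long-time behaviour of the flows of Fang, Lai and Ma, and of their mixed-degree versions, on every compact Kähler manifold and with no stability assumption. Each flow converges, smoothly outside an analytic set, to a canonical solution at the minimal birational slope. The distribution of the slope function, including the volume lost in the limit, converges to a measure computed by intersection numbers. This measure minimizes all convex energies at once. As a consequence, the Lejmi–Székelyhidi lower bound for the energy of the J-flow is always sharp.

## 1. Introduction

Let $(X,\omega)$ be a compact connected Kähler manifold of dimension $n\ge2$, let $\beta=[\omega]$, and let $\alpha$ be a Kähler class. Put $dd^c=\frac{i}{2\pi}\partial\bar\partial$. Fix $a_1,\dots,a_n\ge0$, not all zero. For a positive $(1,1)$-form $\chi$ set
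$$Q(\chi)=\sum_{k=1}^n a_k\frac{\chi^{n-k}\wedge\omega^k}{\chi^n}.$$
For Kähler forms $\chi\in\alpha$, the average $c$ of $Q(\chi)$ against $\chi^n$ is cohomological. The equation $Q(\chi)=c$ is X. X. Chen's equation of mixed degrees, with nonnegative coefficients.

A *speed* is a smooth function $g$ on $(0,\infty)$ such that $g'>0$ and $s\mapsto g(e^s)$ is convex. We study
$$\dot\varphi=\mathrm{const}-g(Q(\chi_t)),\qquad \chi_t=\chi_0+dd^c\varphi_t\in\alpha,\qquad\varphi_0=0.\tag{1}$$
The inverse $\sigma_k$-flow of [FLM] has one nonzero coefficient $a_k$ and $g(y)=y^{1/k}$. For $k=1$ it is the J-flow. The *cone condition at level $\lambda$* is
$$\lambda n\chi^{n-1}-\sum_{k<n}a_k(n-k)\chi^{n-k-1}\wedge\omega^k\ge0.\tag{2}$$

### Previous results

*Stable case.* Smooth solvability is equivalent to the strict cone condition at level $c$. This is due to Song–Weinkove [SW] for $k=1$, Fang–Lai–Ma [FLM] for each $k$, and Collins–Székelyhidi [CS] for mixed degrees. Numerical criteria were proved in [C, DP, So, FM].

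*Semistable case.* Murakami [Mu] constructed weak solutions. Fu–Li–Zhang–Zhang [FLZZ] proved regularity off the null locus for a large class of semistable equations.

*Unstable case.* Fang–Lai [FL] analysed (1) under Calabi symmetry. Datar–Mete–Song [DMS] introduced the minimal slope for the J-equation and conjectured that a canonical solution exists at that slope. Liu [Liu] recently proved this, together with convergence of the J-flow. Lejmi–Székelyhidi [LS] bounded the energy of the J-flow from below by test configurations and studied the bound in symmetric examples.

To my knowledge, no general convergence theorem was known in the unstable case for $1<k<n$. Even for $k=1$, convergence as a current does not describe the volume that concentrates on the singular set, and so does not determine the limiting energy. We settle both questions.

### Results

A *model* is a nef and big class $L=\pi^*\alpha-[D]$, where $\pi:Y\to X$ is a composition of blow-ups with smooth centres and $D\ge0$ is a real divisor. Put
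$$\deg L=\sum_k a_k\,L^{n-k}\cdot\pi^*\beta^k,\qquad \zeta=\inf_L\frac{\deg L}{L^n}.\tag{3}$$

**Theorem A (convergence).** *We have $\zeta=\sup_\chi\min_XQ(\chi)>0$, where $\chi$ runs over the Kähler forms in $\alpha$. There is exactly one closed positive current $T_\infty\in\alpha$ whose absolutely continuous part satisfies $Q\le\zeta$ almost everywhere. Outside a proper analytic set $Z$ it is a smooth Kähler metric with $Q(T_\infty)=\zeta$.*

*For every speed and every initial metric, the flow (1) exists for all time, and $\chi_t\to T_\infty$ as currents on $X$ and in $C^\infty_{\rm loc}(X\setminus Z)$.*

Let $\sigma_\chi$ be the push-forward of the measure $\chi^n$ by the function $Q(\chi)$.

**Theorem B (the limiting law).** *There is a compactly supported measure $\nu$ on $(0,\infty)$ with the following properties.*

1. *For every speed and every initial metric, $\sigma_{\chi_t}\to\nu$ weakly.*
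2. *For every convex function $f$ on $(0,\infty)$,*
$$\int_Xf(Q(\chi_t))\,\chi_t^n\ \searrow\ \int f\,d\nu=\inf_{\chi\in\alpha}\int_Xf(Q(\chi))\,\chi^n.$$
3. *For every $\lambda>0$,*
$$\int(\lambda-y)_+\,d\nu(y)=\sup_L\,(\lambda L^n-\deg L)_+.$$

*In particular, $\nu$ depends only on $X,\alpha,\beta$ and the $a_k$.*

This is the analogue of the Atiyah–Bott picture [AB], in which the Harder–Narasimhan type of a bundle minimizes every convex curvature functional.

Call a closed positive current $T\in\alpha$ *tame* if $\pi^*T=\eta+[D]$ for some model $L_T=\pi^*\alpha-[D]$ and some smooth form $\eta\ge0$. Set
$$m(\lambda)=\sup\{L_T^n:\ T\text{ is tame and satisfies (2) almost everywhere}\}.$$

**Theorem C (the lost volume).** *The measure $\nu$ is supported in $[\zeta,\infty)$, and $\nu([\zeta,\lambda])=m(\lambda)$ for all $\lambda\ge\zeta$. There $m^{1/n}$ is a concave function of $\log\lambda$. The support of $\nu$ is an interval, possibly a point, and*
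$$\nu=\Big(\int_{X\setminus Z}T_\infty^n\Big)\delta_\zeta+p(y)\,dy$$
*with $p$ bounded.*

Thus the cone condition of [FLM] governs the unstable flow at every level. In contrast with vector bundles, the lost volume always has a continuous distribution of slopes.

**Corollary D.** *Let $\alpha$ be the class of an ample line bundle and let $Q=\operatorname{tr}_\chi\omega$. Then*
$$\inf_\chi\|Q(\chi)-c\|_{L^2(\chi^n)}=\sup_{\mathcal X}\Big(\frac{-J^\infty(\mathcal X)}{\|\mathcal X\|}\Big)_+,$$
*where $\mathcal X$ runs over test configurations of nonzero norm (see §9).*

For the J-flow, the existence, uniqueness and convergence in Theorem A are Liu's. As far as I know, Theorems B and C and Corollary D are new already for the J-flow. The only recent result used in the proofs is the regularization theorem quoted as Proposition 4.1.

## 2. Pointwise facts and long-time existence

Let $x_1\ge\dots\ge x_n>0$ be the eigenvalues of a form $H$ with respect to $\omega$. For nonempty $I\subset\{1,\dots,n\}$ put $x_I=\prod_{i\in I}x_i$ and $b_I=a_{|I|}/\binom n{|I|}$. Then
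$$Q(H)=\sum_I\frac{b_I}{x_I}.\qquad\text{Define}\qquad P(H)=\max_i\sum_{I\not\ni i}\frac{b_I}{x_I}.$$
The maximum is attained at $i=1$, and $P<Q$. Condition (2) says $P\le\lambda$. The letter $R$ stands for either $P$ or $Q$.

A symmetric convex function of the eigenvalues is a convex function of the matrix. Hence $R$ is log-convex. It is nonincreasing, and $R(sH)\le s^{-n}R(H)$ for $0<s\le1$.

The function $Q$ is strictly decreasing and is convex in $(\log x_i)$, so it is strictly convex in $H$. Also $Q^{-1/n}$ is concave, being a negative power mean of the concave functions $x_I^{1/n}$.

Fix $k$ with $a_k>0$. We have
$$Q(H)\ge a_k(\omega^n/H^n)^{k/n},\tag{4}$$
$$P(H)\le\Lambda\ \Longrightarrow\ (Q-P)(H)\,H^n\ge c_\Lambda\,\omega^n,\qquad c_\Lambda>0.\tag{5}$$
The first is the arithmetic–geometric mean inequality. For the second, note that $(Q-P)H^n/\omega^n=\sum_{I\ni1}b_Ix_{I^c}$, which settles the case $k=n$. If $k<n$, the bound on $P$ bounds $x_{n-k+1}$ from below, and we use the term with $I^c=\{2,\dots,n-k+1\}$.

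Let $F=-g\circ Q$, a concave function of $H$, and write $F_i=\partial F/\partial x_i>0$. Since $F$ is symmetric and concave in $(\log x_i)$,
$$(F_{ij}+\delta_{ij}F_i/x_i)\le0,\qquad x_1F_1\le\dots\le x_nF_n.\tag{6}$$
Direct differentiation gives
$$Qg'(Q)\le\sum x_iF_i\le nQg'(Q).\tag{7}$$

Write $\mathcal L$ for the linearization of $F$ at a Kähler form $\chi$. The next lemma is the computation of [FLM, §3].

**Lemma 2.1.** *At a point, choose $\omega$-normal coordinates diagonalizing $\chi$, with $\chi_{1\bar1}=x_1$. Put $\ell=\log(\chi_{1\bar1}/\omega_{1\bar1})$. At that point,*
$$\mathcal L\ell\ge \frac{(F(\chi))_{1\bar1}}{x_1}-C_0\sum F_i,$$
*where $C_0$ depends only on $\omega$.*

*Proof.* We have
$$(F(\chi))_{1\bar1}=\sum F_i\chi_{i\bar i,1\bar1}+\sum F_{ij}\chi_{i\bar i,1}\overline{\chi_{j\bar j,1}}+\sum_{i\ne j}\frac{F_i-F_j}{x_i-x_j}|\chi_{i\bar j,1}|^2,$$
with the quotients read as limits when eigenvalues coincide. All these quotients are nonpositive, and (6) gives $(F_i-F_1)/(x_i-x_1)\le-F_i/x_1$.

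Since $\chi_{i\bar1,1}=\chi_{1\bar1,i}$, the last two sums total at most $-\sum_iF_i|\chi_{1\bar1,i}|^2/x_1$. Commuting derivatives gives $|\chi_{i\bar i,1\bar1}-\chi_{1\bar1,i\bar i}|\le C_0x_1$. Now divide by $x_1$. ∎

The function $\ell$ touches $\log x_1$ from below, so it can replace $\log x_1$ in the maximum principle.

We use the following standard regularity fact. If $Q$ lies between two positive constants and $x_1$ is bounded, then $x_n$ is bounded below, and all derivatives of $\chi_t$ satisfy interior bounds. This follows from the Krylov–Safonov estimate for $\dot\varphi$, the complex Evans–Krylov theorem [TWWY] and Schauder theory, as in [FLM, Appendix B].

**Lemma 2.2.** *The flow exists for all time, and $\min Q(\chi_0)\le Q(\chi_t)\le\max Q(\chi_0)$.*

*Proof.* The bounds follow from $(\partial_t-\mathcal L)\dot\varphi=0$. Choose $A$ with $A\chi_0\ge C_0\omega$. Lemma 2.1 and (7) give $(\partial_t-\mathcal L)(\ell-A\varphi)\le C$. Hence $x_1\le Ce^{Ct}$, and the flow continues. ∎

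## 3. The limiting law

We prove parts 1 and 2 of Theorem B. Let $\Omega_\chi$ be the left side of (2) with $\lambda$ replaced by the function $Q(\chi)$. It is positive because $P<Q$, and
$$DQ(\chi)[\xi]\,\chi^n=-\xi\wedge\Omega_\chi,\qquad d\Omega_\chi=n\,dQ\wedge\chi^{n-1}.\tag{8}$$
For smooth $f$, integration by parts along (1) gives
$$\frac d{dt}\int f(Q)\chi^n=\int dd^c\dot\varphi\wedge\big(nf(Q)\chi^{n-1}-f'(Q)\Omega_\chi\big)=-\int f''(Q)g'(Q)\,dQ\wedge d^cQ\wedge\Omega_\chi.$$
So $\int f\,d\sigma_{\chi_t}$ is nonincreasing whenever $f$ is convex on the range $K$ of $Q(\chi_0)$. A smooth function on $K$ is a difference of convex ones. Hence $\sigma_{\chi_t}$ converges to a measure $\nu$ on $K$, which a priori depends on $g$ and $\chi_0$.

Let $\mathcal E$ and $\mathcal E_Q$ be the usual energy functionals [FLM, §4], with variations
$$\delta\mathcal E=\int\delta\varphi\,\chi^n,\qquad\delta\mathcal E_Q=\int\delta\varphi\,Q(\chi)\chi^n.$$
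They are increasing in $\varphi$ and Lipschitz for the supremum norm.

Take the constant in (1) to be zero and put $f_g(y)=yg(y)$. Then $f_g''\ge g'>0$, and
$$\frac d{dt}\mathcal E_Q(\varphi_t)=-\int f_g\,d\sigma_{\chi_t}.$$
By the maximum principle, two solutions with the same speed stay at bounded distance. Therefore $e_g=\lim_t\int f_g\,d\sigma_{\chi_t}$ does not depend on the initial metric. By monotonicity,
$$e_g=\inf_\chi\int f_g\,d\sigma_\chi.\tag{9}$$

Now let $h$ be a second speed. Choose $C>0$ so that $Cf_g-f_h$ is convex on $K$. Run the $h$-flow from the metric $\chi_t$ of the $g$-flow, and let $\sigma'$ be its limiting law. Monotonicity and (9) give
$$0\le\int f_h\,d\sigma_{\chi_t}-e_h\le C\int f_g\,d(\sigma_{\chi_t}-\sigma')\le C\Big(\int f_g\,d\sigma_{\chi_t}-e_g\Big).$$
The right side tends to zero. Thus $\int f_h\,d\nu=e_h$ for every speed $h$.

Taking $h=y,y^2,\dots$ determines all moments of $\nu$ of order at least two. Its mass is $\alpha^n$ and its first moment is $c\alpha^n$. So $\nu$ is independent of $g$ and $\chi_0$, which proves part 1. Part 2 follows from monotonicity, since the flow can start at any metric. ∎

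From now on we write
$$W(\lambda)=\int(\lambda-y)_+\,d\nu=\inf_\chi\int(\lambda-Q(\chi))_+\chi^n,\qquad \Phi_\lambda(L)=\lambda L^n-\deg L.$$

## 4. Subsolutions and duality

Extend $R$ to semipositive forms by $R(H)=\lim_{\varepsilon\downarrow0}R(H+\varepsilon\omega)\in[0,\infty]$. For a positive current $T$, the symbol $R(T)$ means $R(T_{\rm ac})$, and inequalities for it hold almost everywhere.

Call a tame current *regular* if $\eta$ is Kähler, $D$ is rational, and $\operatorname{supp}D$ contains the exceptional set of $\pi$. A regular current dominates a positive multiple of $\omega$. Its potential is smooth off the analytic set $\pi(\operatorname{supp}D)$ and tends to $-\infty$ on that set. Replacing $\eta$ by any Kähler form in its class gives another regular current.

For each $\pi$ there is an effective divisor $E$, with support the exceptional set, such that $\pi^*\alpha-[E]$ is Kähler. Take convex combinations with this class and slightly increase the coefficients of the divisor. This shows that every model is a limit of models of regular currents. It also shows that for tame $T$ there are regular $T_s$ with $(T_s)_{\rm ac}\ge(1-s)T_{\rm ac}$ and $L_{T_s}\to L_T$ as $s\to0$.

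Every model has $L^n\le\alpha^n$. By Hironaka's theorem, any finite set of modifications of $X$ is dominated by one composition of blow-ups with smooth centres.

We quote a refinement of Demailly's regularization theorem. It is due to Liu [Liu] for the J-equation and is proved in this form in [FLZZ, §2.2].

**Proposition 4.1.** *Let $\mathcal C$ be a closed convex set of $(1,1)$-forms, defined by a condition on the $\omega$-eigenvalues and stable under addition of semipositive forms. Let $u$ be quasi-plurisubharmonic with $(\chi_0+dd^cu)_{\rm ac}\in\mathcal C$ almost everywhere. For each $\varepsilon>0$ there is a quasi-plurisubharmonic $u_\varepsilon$ such that*
$$(\chi_0+dd^cu_\varepsilon)_{\rm ac}+\varepsilon\omega\in\mathcal C\quad\text{almost everywhere},$$
*and such that on some modification $u_\varepsilon$ is locally $b\log|s|^2$ plus a smooth function, with $b>0$ and $s$ holomorphic.*

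Apply this to $\mathcal C=\{H\ge0:R(H)\le\lambda\}$, mix the result with a small multiple of $\chi_0$, and perturb as above. We obtain:

**(Reg)** If some closed positive $T\in\alpha$ has $R(T)\le\lambda$, then for every $\varepsilon>0$ some regular current has $R\le\lambda+\varepsilon$.

**Lemma 4.2.** *Let positive $(1,1)$-currents $H_j$ converge weakly to $T$. Suppose $R(H_j)\le r_j$, where the integrable functions $r_j$ converge to the constant $\lambda$ as distributions. Then $R(T)\le\lambda$. The same holds for nets.*

*Proof.* In a local $\omega$-unitary frame, $R$ is the supremum of countably many affine functions $b-\operatorname{tr}(BH)$ with $B\ge0$. The inequalities of measures $b-\operatorname{tr}(BH_j)\le r_j$ pass to the limit. Take absolutely continuous parts. ∎

The next lemma is a nonlinear form of Lamari's duality [La]. Liu uses a related statement for the J-equation.

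**Lemma 4.3.** *Let $\lambda>0$, and suppose no closed positive $T\in\alpha$ has $R(T)\le\lambda$. Then:*

1. *There is a smooth $\theta\in\alpha$ such that $R(\theta)>\lambda$ wherever $\theta>0$.*
2. *There is a smooth probability volume form $\mu$ such that $\int R(T)\,\mu>\lambda$ for every closed positive $T\in\alpha$ with $T_{\rm ac}>0$ almost everywhere.*

*Proof.* Consider the convex set of smooth pairs $(H+dd^cv,r)$ with $H>0$ and $r>R(H)$. Here $H$ need not be closed. Use the weak topology defined by pairing with smooth forms $(G,\mu)$ of bidegrees $(n-1,n-1)$ and $(n,n)$.

Suppose a net in this set converges to $(\chi_0,\lambda)$. Pairing with $\omega^{n-1}$ shows that the masses of the $H_j$ are eventually bounded. A subnet converges to a positive current $T$. Since $\chi_0-T=\lim dd^cv_j$, the current $T$ is closed and lies in $\alpha$. Lemma 4.2 then contradicts the hypothesis.

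By Hahn–Banach there are smooth $G,\mu$ and $\delta>0$ such that all our pairs satisfy
$$\int(H+dd^cv)\wedge G+\int r\mu\ge\int\chi_0\wedge G+\lambda\int\mu+\delta.$$
Necessarily $dd^cG=0$, $G\ge0$ and $\mu\ge0$. Add small multiples of $\omega^{n-1}$ and $\omega^n$, decrease $\delta$, and rescale. We may then assume $G>0$, $\mu>0$ and $\int\mu=1$.

Define pointwise $\kappa=\inf_{H>0}(H\wedge G+R(H)\mu)$. It is continuous, because it is a finite concave function of $(G,\mu)$ on an open cone. Patching near-minimizers by a partition of unity, and using convexity of $R$, gives $\int\kappa>\int\chi_0\wedge G+\lambda$.

The elliptic operator $v\mapsto dd^cv\wedge G$ has index zero, and its kernel is the constants. Since $dd^cG=0$, its image consists exactly of the top forms of integral zero. So there is $\theta=\chi_0+dd^cv$ with $\theta\wedge G+\lambda\mu<\kappa$. That is, at every point,
$$(H-\theta)\wedge G+(R(H)-\lambda)\mu>0\qquad\text{for all }H>0.$$
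Taking $H=\theta$ proves part 1. For part 2, take $H=T_{\rm ac}$ and use $\int T_{\rm ac}\wedge G\le\int T\wedge G=\int\theta\wedge G$. ∎

For the moment, define $\zeta$ as the infimum of the $\lambda$ for which some closed positive $T\in\alpha$ has $Q(T)\le\lambda$. It is attained, by weak compactness and Lemma 4.2. In §5 we show that it agrees with (3).

**Proposition 4.4.** $\zeta=\sup_\chi\min_XQ(\chi)$.

*Proof.* Let $\chi$ be Kähler, and let $T=\chi+dd^cu$ be regular with $Q(T)\le\zeta+\varepsilon$. At a maximum of $u$ we have $T\le\chi$. Hence $\min Q(\chi)\le\zeta+\varepsilon$.

Conversely, let $0<\lambda<\zeta$ and take $\theta=\chi_0+dd^cv$ from Lemma 4.3. Choose $A$ with $A\chi_0\ge C_0\omega$ and put $N=An+1$. We claim that for every smooth $f$ the equation
$$-\log Q(\chi_0+dd^cu)=N(u-f),\qquad\chi_0+dd^cu>0,\tag{10}$$
has a smooth solution.

For $f=N^{-1}\log Q(\chi_0)$ it is solved by $u=0$. Join this function linearly to the given $f$ and use the continuity method, with $g=\log$. The linearization $\mathcal L-N$ is invertible. Evaluating (10) at the extrema of $u$ bounds $u$, and hence bounds $\log Q$. At a maximum of $\log x_1-Au$, Lemma 2.1 and (7) give
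$$0\ge N(x_1-C)/x_1-An.$$
So $x_1\le NC$ there, and $x_1$ is bounded everywhere. Evans–Krylov and Schauder estimates prove the claim.

Take $f=v+N^{-1}\log\lambda$, so that $\chi=\chi_0+dd^cu$ satisfies $Q(\chi)=\lambda e^{-N(u-v)}$. At a maximum of $u-v$ we have $0<\chi\le\theta$, hence $Q(\chi)\ge Q(\theta)>\lambda$. Therefore $u-v<0$ everywhere, and $Q(\chi)>\lambda$ everywhere. ∎

## 5. The intersection formula

**Proposition 5.1.** *Every model satisfies $\Phi_\lambda(L)\le W(\lambda)$.*

*Proof.* We adapt Berman's approximation of envelopes [Be]. Fix a Kähler form $\chi\in\alpha$, and omit $\pi^*$ from the notation. We may assume that $L$ comes from a regular current, so that $\chi+dd^cu_0=\eta_0+[D]$ on $Y$.

Choose $N$ with $ND$ integral, so that $e^{Nu_0}$ is smooth. By the Aubin–Yau theorem there is a Kähler form $\eta=\eta_0+dd^cv$ with
$$\eta^n=e^{Nv}\big(e^{Nu_0}\chi^n+\varepsilon\eta_0^n\big).$$
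Put $u=u_0+v$ and $h=e^{Nu}$. The maximum of $u$ lies off $D$, and there $h\chi^n\le\eta^n\le\chi^n$. Thus $0\le h\le1$.

In particular $v\le-u_0$. By compactness of normalized $\eta_0$-plurisubharmonic functions, $\sup v$ is bounded above independently of $\varepsilon$. Hence $\int h\chi^n=L^n-O_N(\varepsilon)$.

Off $D$ we have $\eta=\chi+dd^cu$ and $h\,dd^cu\le N^{-1}dd^ch$. Convexity of $Q$ and (8) give
$$\deg L=\int Q(\eta)\eta^n\ge\int Q(\eta)\,h\chi^n\ge\int Q(\chi)\,h\chi^n-\frac1N\int_Y dd^ch\wedge\Omega_\chi.$$
The last integral equals $\int h\,dd^c\Omega_\chi$, which is bounded in terms of $\chi$ alone. Therefore
$$\Phi_\lambda(L)\le\int(\lambda-Q(\chi))_+\chi^n+C_\chi/N+O_N(\varepsilon).$$
Let $\varepsilon\to0$, then $N\to\infty$, and take the infimum over $\chi$. ∎

**Proposition 5.2.** *For $\lambda\ge\zeta$ and $\varepsilon>0$ there is a regular $T$ with*
$$Q(T)\le\lambda+\varepsilon,\qquad\Phi_{\lambda+\varepsilon}(L_T)\ge W(\lambda)-\varepsilon.$$

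*Proof.* If $W(\lambda)\le\varepsilon$, this follows from (Reg). Otherwise define $b>0$ by $b\beta^n=W(\lambda)-\varepsilon$, and put
$$\widetilde Q(H)=Q(H)+b\,\omega^n/H^n.$$
This operator is of the same type as $Q$, so §4 applies to it.

If a Kähler form $\chi\in\alpha$ had $\widetilde Q(\chi)>\lambda$ everywhere, then $(\lambda-Q(\chi))_+\chi^n\le b\omega^n$. This would give $W(\lambda)\le b\beta^n$, which is false. By Proposition 4.4 and (Reg), some regular $T$ has $\widetilde Q(T)\le\lambda+\varepsilon$. Integrate this inequality against $T_{\rm ac}^n$. ∎

By Proposition 4.4, $W(\lambda)=0$ for $\lambda\le\zeta$. So $\nu$ is supported in $[\zeta,\infty)$, and Propositions 5.1 and 5.2 prove part 3 of Theorem B.

Proposition 5.1 also gives $\deg L\ge\zeta L^n$ for all models, while (Reg) gives models with $\deg L\le(\zeta+\varepsilon)L^n$. Hence the two definitions of $\zeta$ agree.

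## 6. Strict subsolutions and uniqueness

The next lemma tests Lemma 4.3 with Yau's theorem, in the spirit of Chiose and Popovici [Po]. It replaces the mass concentration argument used for the J-equation in [Liu].

By (Reg) there are regular currents with $Q\le\zeta+1/j$. Let $L_j$ be their models. By (4) there is $v_0>0$ with $L_j^n\ge2v_0$ for all $j$.

**Lemma 6.1.** *Let $R,\lambda,\mu$ be as in Lemma 4.3. Let $\rho\ge0$ be smooth, with $r=\int\rho\,\omega^n\le v_0$. Suppose that at every point, for all $H>0$ and all $M\in[0,\alpha^n]$,*
$$H^n\ge M\mu+\rho\omega^n\ \Longrightarrow\ Q(H)H^n\ge M R(H)\mu+2\zeta\rho\,\omega^n.\tag{11}$$
*Then $\lambda\le\zeta-\zeta r/\alpha^n$.*

*Proof.* Put $M=L_j^n-r-1/j$, which lies in $[v_0/2,\alpha^n]$ for large $j$. By Yau's theorem there is a Kähler form $\eta\in L_j$ whose volume form is $\pi^*(M\mu+\rho\omega^n)$ plus a positive volume form of mass $1/j$. Apply Lemma 4.3(2) to the corresponding regular current and integrate (11):
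$$M\lambda+2\zeta r\le\deg L_j\le(\zeta+1/j)(M+r+1/j).$$
So $\lambda\le\zeta-\zeta r/M+O(1/j)$. Let $j\to\infty$. ∎

**Proposition 6.2.** *There are $\lambda_*<\zeta$ and a regular current $S$ with $P(S)\le\lambda_*$.*

*Proof.* Choose $s>0$ with $s\beta^n\le v_0$ and $2\zeta s\le c_{2\zeta}$, the constant in (5). If $H^n\ge M\mu+s\omega^n$, then
$$QH^n\ge MP\mu+sP\omega^n+(Q-P)H^n\ge MP\mu+2\zeta s\,\omega^n.$$
The last step is clear if $P\ge2\zeta$, and follows from (5) otherwise. So (11) holds with $R=P$ and $\rho=s$, for every $\mu$.

By Lemmas 4.3 and 6.1, a closed positive current in $\alpha$ with $P\le\lambda$ exists whenever $\lambda>\zeta-\zeta s\beta^n/\alpha^n$. Apply (Reg). ∎

**Proposition 6.3.** *Exactly one closed positive current $T_\infty\in\alpha$ has $Q\le\zeta$. It satisfies $Q=\zeta$ almost everywhere.*

*Proof.* Suppose $Q(T)\le\zeta$, and $Q(T)\le\zeta-\gamma$ on a set $\Sigma$ of positive measure, where $\gamma>0$. For $0<\lambda<\zeta$ let $\mu$ be given by Lemma 4.3 with $R=Q$. Then $\lambda<\zeta-\gamma\mu(\Sigma)$, so $\mu(\Sigma)\to0$ as $\lambda\uparrow\zeta$.

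Fix a small $s>0$. Choose a smooth $\rho$ with $0\le\rho\le s$, equal to $s$ on $\{\mu\le s\omega^n\}$ and zero on $\{\mu\ge2s\omega^n\}$. For $\lambda$ close to $\zeta$, Chebyshev's inequality gives $r\ge\frac s2\int_\Sigma\omega^n$.

We check (11), which is trivial where $\rho=0$. Elsewhere put $a=M\mu/\omega^n\le2s\alpha^n$ and $h=H^n/\omega^n\ge a+\rho$. The function $h^{-k/n}(h-a)$ is nondecreasing in $h$, so (4) gives
$$Q(H)(h-a)\ge a_k(a+\rho)^{-k/n}\rho\ge2\zeta\rho$$
once $s$ is small, independently of $\lambda$. Lemma 6.1 now keeps $\lambda$ away from $\zeta$, a contradiction. Hence $Q(T)=\zeta$ almost everywhere.

The rest follows Liu's argument for $k=1$. Let $T=\chi_0+dd^cu$ and $T'=\chi_0+dd^cu'$ both have $Q\le\zeta$. So does their average, and strict convexity gives $T_{\rm ac}=T'_{\rm ac}$. With $\tau=e^u/(e^u+e^{u'})$ we have
$$\chi_0+dd^c\log(e^u+e^{u'})\ge T_{\rm ac}+\tau(1-\tau)\,d(u-u')\wedge d^c(u-u').$$
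This follows from the formula for smooth functions by local convolution and Fatou's lemma. The current on the left therefore has $Q\le\zeta$, so its absolutely continuous part is $T_{\rm ac}$. Thus the function $u-u'\in W^{1,1}(X)$ has zero gradient, and $T=T'$. ∎

## 7. Convergence: proof of Theorem A

Normalize the flow as $\dot\varphi=g(\zeta)-g(Q)$, and put $M(t)=\max_X\varphi_t$. Recall that $\int(M(t)-\varphi_t)\,\omega^n\le C$. For every $\varepsilon>0$,
$$M(t)\ge-\varepsilon t-C_\varepsilon,\qquad M(t)\le M(s)+\varepsilon(t-s)+C_\varepsilon\quad(s\le t).\tag{12}$$
For the first bound, compare with a regular current having $g(Q)\le g(\zeta)+\varepsilon$. The maximum principle applies because its potential tends to $-\infty$ at the singular set. For the second, compare from time $s$ with a Kähler form having $g(Q)\ge g(\zeta)-\varepsilon$, which exists by Proposition 4.4. In particular, $\varphi_t/t\to0$ in $L^1$.

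### Weak convergence

We extend a differential inequality used in [Liu]. Concavity of $Q^{-1/n}$ means $D^2\log Q\ge\frac1n(D\log Q)^2$. Since $Q$ stays in a compact interval, $D^2F\le-c_1(DF)^2$ along the flow, with $c_1>0$. Differentiating the flow twice in time gives
$$(\partial_t-\mathcal L)\ddot\varphi\le-c_1\ddot\varphi^2,\qquad\text{hence}\qquad\ddot\varphi\le\frac1{c_1t}.$$
For every $\delta>0$ it follows that
$$\dot\varphi_t\ge\frac{\varphi_{(1+\delta)t}-\varphi_t}{\delta t}-C\delta.$$
So the negative part of $\dot\varphi_t$ tends to zero in $L^1(\omega^n)$, and so does $(Q(\chi_t)-\zeta)_+$. By Lemma 4.2 and Proposition 6.3, $\chi_t\to T_\infty$ weakly.

### Estimates

**Proposition 7.1.** *Let $S=\chi_0+dd^c\psi$ be any regular current with $\psi\le0$ and $\sup P(S)<\zeta$. There are constants $A,C$ such that for all $t$,*
$$\varphi_t-M(t)\ge\psi-C,\qquad\chi_t\le Ce^{-A\psi}\omega.$$

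*Proof.* As in Weinkove's method and in [FLM], the second-order estimate comes first. Choose $\delta>0$ and $0<\lambda_1<\lambda_2<\zeta$ such that $S'=S-\delta\omega$ satisfies $S'\ge\delta\omega$ and $P(S')\le\lambda_1$. Put
$$\varepsilon=g(\zeta)-g(\lambda_2),\qquad w=\varphi-\varepsilon t-\psi.$$
Work off the poles of $\psi$, in a frame diagonalizing $\chi_t$. Let $s_i$ be the diagonal entries of $S'$. By convexity and unitary invariance, $P(s_1,\dots,s_n)\le\lambda_1$. We have
$$(\partial_t-\mathcal L)w=\delta\sum F_i+B,\qquad B=g(\lambda_2)-g(Q)+\sum F_i(s_i-x_i).$$

We claim that $B\ge0$ when $x_1$ exceeds a uniform constant. By (6) and (7), $B\ge\delta F_n-C\ge c_2/x_n-C$ with $c_2>0$. So we may assume that $x_n$ is bounded below. Then $x_1F_1\le C/x_1$. Concavity of $F$, applied at the vector $(x_1,s_2,\dots,s_n)$, gives
$$B\ge g(\lambda_2)-g\big(Q(x_1,s_2,\dots,s_n)\big)-x_1F_1\ge g(\lambda_2)-g(\lambda_1+C/x_1)-C/x_1.$$
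This proves the claim.

Fix $\tau>0$ and choose $A$ with $A\delta>C_0$. By the claim and Lemma 2.1, $x_1$ is uniformly bounded at a maximum of $\log x_1-Aw$ on $X\times[0,\tau]$. Let $w_*$ be the minimum of $w$ on this set, attained at a time $t_0$. Then
$$x_1\le Ce^{A(w-w_*)}\quad\text{on }X\times[0,\tau].\tag{13}$$

The function $v=e^{-A(w(\cdot,t_0)-w_*)}$ is continuous, with maximum $1$. Off the poles, (13) gives
$$\Delta_\omega v\ge-Av\operatorname{tr}_\omega\chi_{t_0}\ge-C.$$
This inequality extends across the poles, since $v$ is bounded and they form an analytic set. By the mean value inequality on a small ball, $\int v\,\omega^n$ has a uniform positive lower bound.

Hence $w(\cdot,t_0)\le w_*+C$ on a set whose measure is uniformly bounded below. Since $\psi\le0$ and $\int(M-\varphi)\,\omega^n\le C$, we get $M(t_0)-\varepsilon t_0\le w_*+C$. By (12),
$$M(\tau)-\varepsilon\tau\le w_*+C.$$
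At time $\tau$ this gives $\varphi-M\ge\psi-C$ and $w-w_*\le C-\psi$. Now use (13). ∎

Take $S$ from Proposition 6.2 and let $Z$ be its set of poles. Proposition 7.1 and interior regularity bound all derivatives of $\chi_t$, and bound $\chi_t$ from below, on compact subsets of $X\setminus Z$. The weak convergence is therefore smooth there. This completes the proof of Theorem A. ∎

## 8. The lost volume: proof of Theorem C

**Concavity.** A convex combination of two tame currents is tame. On a common modification, its model is the same combination of the two models. Log-convexity of $P$ and the Khovanskii–Teissier inequalities show that $m^{1/n}$ is concave in $\log\lambda$ on $(\lambda_*,\infty)$. Since $\lambda_*<\zeta$, the function $m$ is locally Lipschitz on a neighbourhood of $[\zeta,\infty)$.

**Lower bound for $m$.** Let $\zeta\le\lambda_1<\lambda_2<\lambda$. Take $T$ from Proposition 5.2 at level $\lambda_2$, and subtract the inequality $\Phi_{\lambda_1}(L_T)\le W(\lambda_1)$. This gives
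$$(\lambda_2+\varepsilon-\lambda_1)L_T^n\ge W(\lambda_2)-W(\lambda_1)-\varepsilon\ge(\lambda_2-\lambda_1)\,\nu([\zeta,\lambda_1])-\varepsilon.$$
Let $\varepsilon\to0$ and then $\lambda_1\uparrow\lambda$. For $\lambda>\zeta$ we obtain
$$m(\lambda)\ge\sup\{L_T^n:\ T\text{ regular},\ Q(T)\le\lambda\}\ge\nu([\zeta,\lambda)).\tag{14}$$

**Upper bound for $m$.** Let $\lambda\ge\zeta$. Choose a regular $T$ with $P(T)\le\lambda+\varepsilon$ and $L_T^n\ge m(\lambda)-\varepsilon$. Let $T'$ be given by Proposition 5.2 at level $\lambda$.

The divisors $D,D'$ of these currents are rational. Principalize the ideal $\mathcal O(-jD)+\mathcal O(-jD')$ on a common modification, for a sufficiently divisible $j$. Then
$$D=D''+E,\qquad D'=D''+E',$$
where all divisors are effective and $E,E'$ have disjoint supports.

The regularized maximum of the two potentials equals one of them near $E$ and the other near $E'$. It therefore defines a tame current $T''$ with divisor $D''$. Pointwise, $T''$ dominates a convex combination of $T$ and $T'$, so $P(T'')\le\lambda+\varepsilon$. As $L_{T''}-L_T=[E]$ and both classes are nef, $L_{T''}^n\ge L_T^n$.

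Let $\eta_s$ be the segment joining the smooth parts of $\pi^*T'$ and $\pi^*T''$. It satisfies (2) at level $\lambda+\varepsilon$ on a dense set, hence everywhere. Thus
$$\Phi_{\lambda+\varepsilon}(L_{T''})-\Phi_{\lambda+\varepsilon}(L_{T'})=\int_0^1\!\!\int_{E'}\Big((\lambda+\varepsilon)n\eta_s^{n-1}-\sum_{k<n}a_k(n-k)\eta_s^{n-k-1}\wedge\pi^*\omega^k\Big)ds\ge0.$$
For $h>\varepsilon$, Proposition 5.1 now gives
$$W(\lambda+h)\ge\Phi_{\lambda+h}(L_{T''})\ge W(\lambda)-\varepsilon+(h-\varepsilon)(m(\lambda)-\varepsilon).$$
Let $\varepsilon\to0$ and then $h\to0$. We get $m(\lambda)\le\nu([\zeta,\lambda])$.

Together with (14) and continuity of $m$, this proves $m(\lambda)=\nu([\zeta,\lambda])$ for all $\lambda\ge\zeta$. So $\nu$ has bounded density on $(\zeta,\infty)$. Its support is an interval, because a nondecreasing concave function increases strictly until it becomes constant.

**The atom.** Smooth convergence off $Z$ gives $\nu(\{\zeta\})\ge\int_{X\setminus Z}T_\infty^n$.

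Conversely, by Proposition 7.1, $T_\infty$ is less singular than every regular $S$ with $\sup P(S)<\zeta$. Among cohomologous positive currents with potentials locally bounded off an analytic set, the less singular one has the larger non-pluripolar mass [BEGZ, Theorem 1.16]. Hence $\int_{X\setminus Z}T_\infty^n\ge m(\lambda)$ for $\lambda_*<\lambda<\zeta$. Let $\lambda\uparrow\zeta$ and use continuity of $m$. ∎

## 9. Test configurations: proof of Corollary D

Let $\alpha=c_1(\mathcal A)$, and give $\mathcal A$ a metric with curvature $\chi_0$. A test configuration $\mathcal X$ is given by a basis $(s_j)$ of $H^0(X,r\mathcal A)$, with $r$ large, and integer weights $w_j$. Its associated ray is
$$\psi_t=\frac1r\log\sum_je^{w_jt}|s_j|^2.$$
The weights generate a filtration of each $H^0(X,lr\mathcal A)$. The Duistermaat–Heckman measure $\mathrm{DH}$ is the limiting distribution of its jumping numbers divided by $lr$, normalized to have mass $\alpha^n$. It satisfies $\lim\mathcal E(\psi_t)/t=\int y\,d\mathrm{DH}$ (see [BHJ]). With $\bar y$ the mean of $\mathrm{DH}$, put
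$$\|\mathcal X\|^2=\int(y-\bar y)^2\,d\mathrm{DH},\qquad J^\infty(\mathcal X)=\lim_{t\to\infty}\frac{(\mathcal E_Q-c\,\mathcal E)(\psi_t)}t.$$

The inequality $\ge$ in Corollary D is the lower bound of [LS]. By Theorem B, the left side is $V^{1/2}$, where $V=\int(y-c)^2d\nu$. We may assume $V>0$.

Fix a rational $\Lambda>\max Q(\chi_0)$. Choose rationals $\zeta<\lambda_1<\dots<\lambda_N=\Lambda$ dividing $[\zeta,\Lambda]$ into intervals of length less than $\varepsilon$. For $i<N$, (14) gives regular currents $\chi_0+dd^cu_i$ with $Q\le\lambda_i$, whose models satisfy
$$L_i^n\ge\nu([\zeta,\lambda_i))-\varepsilon.$$
Put $u_N=0$ and $L_N=\alpha$. Each $L_i$ is the class of an ample $\mathbb Q$-line bundle $\pi_i^*\mathcal A-D_i$ on a modification $Y_i$.

Take $r$ so divisible that every $r\lambda_i$ is an integer and the section ring of every $rL_i$ is generated by
$$V_i=H^0(Y_i,rL_i)\subset H^0(X,r\mathcal A).$$
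Choose a basis of $V_1$, extend it by vectors of $V_2$ to a basis of $V_1+V_2$, and so on. Give weight $-r\lambda_i$ to the vectors added at step $i$. This defines $\mathcal X$.

Let $\sigma$ be the image of $\mathrm{DH}$ under $y\mapsto-y$. It is supported in $[\zeta,\Lambda]$. Counting products of sections in $V_i$ gives
$$\sigma([\zeta,\lambda_i])\ge L_i^n\ge\nu([\zeta,\lambda_i))-\varepsilon.\tag{15}$$

Let $\varphi_t$ solve $\dot\varphi=-Q$. Sections $s\in V_i$ satisfy $\frac1r\log|s|^2\le u_i+C$, and $u_i-\lambda_it$ is a subsolution of the flow. Hence
$$\psi_t\le\max_i(u_i-\lambda_it)+C\le\varphi_t+C'.$$
Since both energies are increasing, Theorem B yields
$$\int y\,d\sigma\ge\int y\,d\nu,\qquad J^\infty(\mathcal X)\le-\int y^2\,d\nu+c\int y\,d\sigma.\tag{16}$$

Let $\varepsilon\to0$. By (15), the distribution function of any weak limit of the measures $\sigma$ dominates that of $\nu$. By (16), the mean of this limit is at least that of $\nu$. So the limit equals $\nu$.

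It follows that $\|\mathcal X\|^2\to V$ and $\limsup J^\infty(\mathcal X)\le-V$. This proves the corollary. ∎
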